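\documentclass[12pt]{article}
\usepackage[letterpaper,margin=.9in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\ve}{\varepsilon}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Id}{\mathrm{Id}}

\title{A Skorokhod Map for Non-Semimartingale\\ Reflected Brownian Motion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that non-semimartingale reflected Brownian motion in a wedge is a function of the Brownian motion that drives it. Strong existence and pathwise uniqueness hold, with any drift, throughout the range $1\le\alpha<2$. This is the planar case of an extension of the Harrison--Reiman map to all reflection matrices $\Id-Q$ with $Q\ge0$, in any dimension and with no bound on the spectral radius. The map selects the largest solution of a Skorokhod problem in which the path collapses to the origin when it reaches a face where reflection is impossible. For Brownian input, a single exponent decides whether this solution leaves the origin. When it does, it is the only adapted solution that spends no time there. Next, we show that the map governs coupled processors with general service times in heavy traffic and in steady state. With three or more queues the limit can have jumps, and strong coupling makes the system stable at full load.
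\end{abstract}

\section{Introduction}

The subject of this paper is the pathwise construction of reflected Brownian motion (RBM) in regimes where it is not a semimartingale. The basic example is Brownian motion with drift $\mu$ in a planar wedge of angle $\xi$. It is reflected at angles $\theta_1,\theta_2\in(-\pi/2,\pi/2)$ from the inward normals, positive angles pointing toward the vertex. Set $\alpha=(\theta_1+\theta_2)/\xi$. Varadhan and Williams \cite{VW} for $\mu=0$, and Lakner, Liu and Reed \cite{LLR} for general $\mu$, proved that the associated submartingale problem is well posed exactly when $\alpha<2$. The solution is not a semimartingale when $\alpha\ge1$ \cite{W85,LLR}. In that case a linear map turns the wedge into a quadrant with reflection matrix $\Id-Q$, where $Q\ge0$ has spectral radius $\rho(Q)\ge1$. We treat matrices of this form in every dimension.

When $\rho(Q)<1$, RBM is the image of Brownian motion under the Skorokhod map of Harrison and Reiman \cite{HR}. The extended Skorokhod problem of Ramanan \cite{Ram} gives a pathwise construction in the wedge when $\alpha=1$. For $1<\alpha<2$, one can extract a Brownian motion $X$ from the RBM $Z$ so that $Z$ solves the extended Skorokhod problem for $X$ \cite{LRZ,LLR}. It has not been known whether $X$ determines $Z$, and Atar and Budhiraja \cite{AB} point out that no pathwise transformation is available. There is reason for doubt. Each round trip between the two sides multiplies a small difference of solutions by $Q_{12}Q_{21}>1$, and Bass and Burdzy \cite{BB} used such an expansion to disprove pathwise uniqueness for a range of parameters with $\alpha<1$. In higher dimensions, the semimartingale theory \cite{TW} excludes $\rho(Q)\ge1$. Baker, Hambly and Jettkant \cite{BHJ} solved the equation in that case up to a breakdown time, at which their solution ends.

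We construct a Skorokhod map for every $Q\ge0$ and every continuous input, and use it to continue past breakdown. In the wedge, this proves that $X$ does determine $Z$. The argument uses order in place of contraction. Restart the process at $(\ve,\dots,\ve)$ after each breakdown, an approximation that goes back to \cite{VW}. The restarted process lies above every solution. On the other hand, an adapted solution that spends no time at the origin lies above a sequence of excursions with the same law, separated by pauses whose total length vanishes with $\ve$. The two bounds therefore meet. This is a variant of the one-dimensional principle that ordered solutions with the same law coincide; see \cite{LG}.

The motivation given in \cite{LLR} for non-semimartingale RBM is the coupled processor model \cite{FI,CB}, in which a server speeds up when others are idle. The heavy-traffic limit conjectured there was established in \cite{AB} for two queues with exponential service times, and higher dimensions were left open. We show that our map gives the limit for any number of queues, with general service times and arbitrary monotone speeds. The limit need not be continuous, and it undergoes a phase transition that cannot occur for two independently fed queues.

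Section \ref{main} states the results. Sections \ref{sdet} through \ref{sstrong} develop the pathwise theory, Section \ref{squeue} proves the limit theorem, and Section \ref{sstat} treats steady states and examples. A compactness lemma that is used twice is proved in the Appendix.

\section{Main Results}\label{main}

We begin with notation. Let $d\ge2$, $[d]=\{1,\dots,d\}$, $S=\R_+^d$ and $\one=(1,\dots,1)$. Vectors are ordered coordinatewise, $\|x\|=\max_i|x_i|$, and $|x|$ is the Euclidean norm. Put $\osc(\psi;J)=\sup_{s,t\in J}\|\psi(t)-\psi(s)\|$. The letters $c$ and $C$, when used in estimates, are positive constants that may change from line to line.

Let $Q$ be a nonnegative $d\times d$ matrix with zero diagonal, and let $R=\Id-Q$ have columns $R_j$. A set $I\subset[d]$ is \emph{regular} if it is empty or the principal submatrix $Q_I$ satisfies $\rho(Q_I)<1$. Otherwise it is \emph{singular}. Subsets of regular sets are regular. With $I(x)=\{i:x_i=0\}$, define
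\[
K=\{0\}\cup\{x\in S: I(x)\text{ is singular}\},\qquad G=S\setminus K .
\]
For $\delta>0$, let $G_\delta$ be the set of $x\in S$ for which $\{i:x_i<\delta\}$ is regular and different from $[d]$. The sets $G$ and $G_\delta$ are increasing: with a point they contain all larger points. Each compact subset of $G$ lies in some $G_\delta$.

A c\`adl\`ag $S$-valued path $\phi$ solves the \emph{Skorokhod problem} (SP) for an input $\psi$ on an interval if $\phi-\psi-Ry$ is constant there, for some nondecreasing $y$ whose coordinate $y_j$ increases only when $\phi_j=0$. We call $y$ the regulator.

\subsection{The Skorokhod Problem with Collapse}

\begin{defn}[Skorokhod Problem with Collapse]\label{csp}
Let $\psi\in C(\R_+,\R^d)$ and $z\in G\cup\{0\}$. A c\`adl\`ag path $\phi:\R_+\to G\cup\{0\}$ with $\phi(0)=z$ solves the Skorokhod problem with collapse (CSP) if the following two conditions hold.
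\begin{itemize}
\item[1.] For $t>0$, $\phi(t)=\phi(t-)$ if $\phi(t-)\in G$, and $\phi(t)=0$ if $\phi(t-)\in K$.
\item[2.] $\phi$ solves the SP for $\psi$ on each compact interval on which it does not vanish.
\end{itemize}
\end{defn}

If $K=\{0\}$, which is always so for $d=2$, all solutions are continuous. We shall see that a solution is determined until it first reaches $0$. Keeping it at $0$ from then on gives the \emph{absorbed solution}.

\begin{thm}\label{det}
For every $Q$, $\psi$ and $z$, the CSP has a largest solution $\Gamma_z(\psi)$. Its restriction to $[0,t]$ depends only on the increments of $\psi$ in $[0,t]$, it is nondecreasing in $z$, and
\begin{equation}\label{restart}
\Gamma_z(\psi)(s+t)=\Gamma_{z'}\big(\psi(s+\cdot)\big)(t),\qquad\text{where } z'=\Gamma_z(\psi)(s).
\end{equation}
\end{thm}

From now on $X$ is a Brownian motion started at $0$, with drift $\mu$ and nonsingular covariance matrix $\Sigma$. For $\mu=0$, let $\Phi$ be the absorbed solution from $\one$ with input $X$. For $L\ge1$ set
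\[
p(L)=\PP(\Phi_t\ge L\one\text{ for some }t),\qquad q(L)=\PP(\|\Phi_t\|\ge L\text{ for some }t).
\]

\begin{thm}\label{expo}
There are $\alpha=\alpha(\Sigma,Q)\in[0,\infty)$ and $C<\infty$ such that
\[
C^{-1}L^{-\alpha}\le p(L)\le L^{-\alpha}\le q(L)\le CL^{-\alpha},\qquad L\ge1.
\]
Moreover, $\alpha<1$ if $\rho(Q)<1$, and $\alpha\ge1$ if $\rho(Q)\ge1$.
\end{thm}

Let $Z^\ve$ be the process that starts at $z$, follows the absorbed solution, and is moved to $\ve\one$ whenever it would be at $0$. The next theorem is our main result.

\begin{thm}\label{strong}
Let $\rho(Q)\ge1$, $\mu\in\R^d$ and $z\in G\cup\{0\}$.
\begin{itemize}
\item[1.] If $\alpha<2$, then $Z=\Gamma_z(X)$ is a strong Markov process, adapted to the augmented filtration of $X$, which a.s.\ spends zero Lebesgue time on $\partial S$. As $\ve\downarrow0$, $Z^\ve\to Z$ in $\PP\otimes e^{-t}dt$ measure.
\item[2.] Let $X$ be a Brownian motion with respect to a filtration $(\mathcal F_t)$. Any $(\mathcal F_t)$-adapted solution of the CSP from $z$ that a.s.\ spends zero time at the origin is indistinguishable from $\Gamma_z(X)$.
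\item[3.] If $\alpha\ge2$, then a.s.\ the absorbed solution is the only solution of the CSP.
\end{itemize}
\end{thm}

For the wedge we use the extended Skorokhod problem (ESP) of \cite[Definition 2.2]{LLR}. It requires that $Z(t)-Z(s)-X(t)+X(s)$ lie in the closed convex cone generated by the reflection directions at the points visited during $(s,t]$. All directions are allowed at the vertex.

\begin{cor}\label{wedge}
Consider a wedge with $1\le(\theta_1+\theta_2)/\xi<2$, a point $z$ in it, and an $(\mathcal F_t)$-Brownian motion $X$ with identity covariance and drift $\mu$. There is a unique continuous adapted process that starts at $z$, solves the ESP for $X$, and spends zero time at the vertex. It is adapted to the augmented filtration of $X$, and its law is the solution of the submartingale problem with drift $\mu$. The exponent of Theorem \ref{expo} equals $(\theta_1+\theta_2)/\xi$.
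\end{cor}

\subsection{Coupled Processors}

Consider $d$ queues with workload vector $W$. Work arrives according to a compound Poisson process $A$ with finite L\'evy measure $\Pi$ on $S$. When the set of empty queues is $I$, the workload of queue $i\notin I$ decreases at speed $c_i(I)>0$. As in \cite{BJL}, we assume that the speeds are monotone: $c_i(I)\le c_i(J)$ if $I\subset J$ and $i\notin J$. Put
\[
c_i=c_i(\emptyset),\qquad \mathbf c=(c_1,\dots,c_d),\qquad Q_{ij}=\frac{c_i(\{j\})-c_i}{c_j}\quad(i\ne j).
\]

\begin{defn}[Heavy-Traffic Sequence]
Fix the speeds. A sequence $(\Pi_n,r_n)$ is a heavy-traffic sequence with drift $\mu$ if $r_n\to\infty$, the finite measures $\Pi_n$ converge weakly to $\Pi$, and
\[
\int xx^\top\Pi_n(dx)\to\Sigma=\int xx^\top\Pi(dx),\qquad r_n\Big(\int x\,\Pi_n(dx)-\mathbf c\Big)\to\mu ,
\]
with $\Sigma$ finite and nonsingular. For the $n$th system we set $W^n(t)=W(r_n^2t)/r_n$ and $X^n(t)=(A(r_n^2t)-r_n^2t\,\mathbf c)/r_n$.
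\end{defn}

The functional central limit theorem gives $X^n\Rightarrow X$.

\begin{thm}\label{ht}
Consider a heavy-traffic sequence with deterministic $W^n(0)\to z\in G\cup\{0\}$. If $\rho(Q)\ge1$ and $Q$ is irreducible, then
\[
(X^n,W^n)\Rightarrow\big(X,\Gamma_z(X)\big),
\]
each coordinate being given the Skorokhod $M_1$ topology. If $\rho(Q)<1$, then $W^n$ converges in law to the Harrison--Reiman RBM.
\end{thm}

When the limit is continuous, the convergence is locally uniform. The speeds $c_i(I)$ with $|I|\ge2$ do not enter the limit.

\begin{thm}\label{stat}
Let $Q$ be irreducible with $\rho(Q)\ge1$.
\begin{itemize}
\item[1.] If $\mu_i<0$ for all $i$, then $\Gamma_z(X)(t)$ converges in law, as $t\to\infty$, to a law $\pi$ that does not depend on $z$. The stationary laws of $W^n$ converge to $\pi$. If $\alpha<2$ then $\pi(\partial S)=0$, and if $\alpha\ge2$ then $\pi=\delta_0$.
\item[2.] Consider one system at full load, $\int x\,\Pi(dx)=\mathbf c$, with $\Sigma$ finite and nonsingular. If $\alpha>2$, then $W$ returns to $0$ in finite mean time and so has a stationary law. If $\alpha<2$, it has none.
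\end{itemize}
\end{thm}

Thus for $\alpha>2$ the unscaled stationary workload stays tight as the arrival rate increases to full load. The next result locates the transition in the symmetric case and shows that jumps do occur.

\begin{prop}\label{ex}
\begin{itemize}
\item[1.] Let $d\ge3$, let $\Sigma$ be diagonal, and let $Q_{ij}=\kappa$ for all $i\neq j$. Then $\alpha=m$ if $\kappa=1/(d-m)$, for $m=1,\dots,d-1$. Also, $\alpha<2$ if $\kappa<1/(d-2)$, and $\alpha>2$ if $\kappa>1/(d-2)$.
\item[2.] If $\alpha<2$ and $\rho(Q_I)>1$ for some $I\ne[d]$, then $\Gamma_z(X)$ is discontinuous with positive probability. For $d=3$ and $\Sigma=\Id$, these conditions hold on a nonempty open set of irreducible matrices.
\end{itemize}
\end{prop}

\begin{rmk}
We have no general formula for $\alpha$ when $d\ge3$, and Theorem \ref{stat} does not decide stability at full load when $\alpha=2$. Theorems \ref{det} through \ref{strong} do not require irreducibility. For reducible $Q$, however, one should not expect all the queues of the processor model to collapse together.
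\end{rmk}

\section{Proof of Theorem \ref{det}}\label{sdet}

We use two known facts about the SP in $\R_+^I$ with matrix $\Id-Q_I$, where $I$ is regular.
\begin{itemize}
\item[(H1)] For each initial point and c\`adl\`ag input there is exactly one solution. The solution and its regulator are Lipschitz functions of these data in the uniform norm \cite{HR}, \cite[Chapter 14]{Whitt}.
\item[(H2)] Let $\phi,\phi'$ be solutions for continuous inputs $\psi,\psi'$, with regulators $y,y'$. If $\phi(0)\le\phi'(0)$ and $\psi'-\psi$ is nondecreasing, then $\phi\le\phi'$ and $y-y'$ is nondecreasing \cite{KW,Rama}.
\end{itemize}

Fix a continuous $\psi$. Let $x\in G$ and $I=I(x)$. While the coordinates outside $I$ are positive, those in $I$ solve a problem of the above type, and their regulator determines the others. So the SP started from $x$ at time $s$ has a unique continuous solution $\Phi_{s,t}(x)$ on a maximal interval $[s,\zeta_s(x))$ during which it stays in $G$. For Brownian input this is the local solution of \cite{BHJ}.

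While a coordinate is positive, its increments are at most those of $\psi_i$. By considering its last zero, we see that these local solutions, and all solutions of the CSP, satisfy
\begin{equation}\label{up}
\phi_i(t)\le\phi_i(s)+\osc(\psi;[s,t]),\qquad s\le t.
\end{equation}
A nonnegative function satisfying \eqref{up} has one-sided limits, since its upper and lower limits from either side must agree. If $\zeta=\zeta_s(x)<\infty$, the left limit of $\Phi_{s,\cdot}(x)$ at $\zeta$ lies in $K$, for otherwise (H1) would extend the solution. We set $\Phi_{s,t}(x)=0$ for $t\ge\zeta$, and also $\Phi_{s,t}(0)=0$ and $\zeta_s(0)=s$. We call $\Phi$ the \emph{flow} and say that it \emph{dies} at $\zeta$.

It follows that a c\`adl\`ag path in $G\cup\{0\}$ solves the CSP if and only if it has no upward jumps and
\begin{equation}\label{flow}
\phi(t)=\Phi_{s,t}(\phi(s))\quad\text{for all } s \text{ and all finite }t\in[s,\zeta_s(\phi(s))].
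\end{equation}
In particular, solutions can be concatenated.

\begin{lem}\label{cont}
Let c\`adl\`ag inputs $\psi^n$ converge locally uniformly to $\psi$. Let $\phi^n$ be c\`adl\`ag paths in $S$ with the following properties.
\begin{itemize}
\item[(i)] $\phi^n(t)\ge\phi^n(t-)$ whenever $\phi^n(t-)\in G$.
\item[(ii)] For all $\delta,T>0$ there are $\ve_n\to0$ such that, on each subinterval of $[0,T]$ during which $\phi^n\in G_\delta$, the path $\phi^n$ solves the SP for an input whose increments are within $\ve_n$ of those of $\psi^n$.
\end{itemize}
If $s_n\ge s$, $s_n\to s$ and $\phi^n(s_n)\to x\in G$, then $\phi^n-\Phi_{s,\cdot}(x)\to0$ uniformly on $[s_n,t]$ for each $t\in(s,\zeta_s(x))$. The increments of the regulators converge as well.
\end{lem}

\begin{proof}
Divide $[s,t]$ into finitely many intervals, on each of which there are a regular $I\ne[d]$ and $\delta>0$ such that the coordinates of the flow outside $I$ are at least $2\delta$. It suffices to treat the first interval. Let $\tau_n$ be the first time after $s_n$ at which $\phi^n_j<\delta$ for some $j\notin I$. Before $\tau_n$ we have $\phi^n\in G_\delta$, and only the regulators in $I$ increase. By (H1), these regulators and all coordinates of $\phi^n$ are uniformly close to those of the flow before $\tau_n$. If $\tau_n$ belonged to the interval for a large $n$, then $\phi_j^n(\tau_n-)\ge3\delta/2$ for all $j\notin I$. By (i) the same would hold at $\tau_n$, contradicting right continuity.
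\end{proof}

In particular, the flow is continuous in its initial point before it dies.

\begin{lem}\label{comp}
If $\phi$ solves the CSP and $\phi(s)\le x\in G$, then $\phi(t)\le\Phi_{s,t}(x)$ for all finite $t\in[s,\zeta_s(x)]$. In particular, $\Phi_{s,t}$ and $\zeta_s$ are nondecreasing on $G\cup\{0\}$.
\end{lem}

\begin{proof}
Write $\chi=\Phi_{s,\cdot}(x)$ and $\zeta=\zeta_s(x)$. Suppose that $t_0=\inf\{t\ge s:\phi(t)\not\le\chi(t)\}<\zeta$. Since $\phi$ has no upward jumps, $\phi(t_0)\le\chi(t_0)$. We show that the order persists for a short time after $t_0$, which is a contradiction.

If $\phi(t_0)\neq0$, take $I=I(\phi(t_0))$. For a short time both paths are positive outside $I$. By (H2), $\phi_I\le\chi_I$ and the regulator of $\phi$ grows at least as fast as that of $\chi$. As $Q\ge0$, the other coordinates also remain ordered.

If $\phi(t_0)=0$, take $I=I(\chi(t_0))$. By right continuity, $\phi_j<\chi_j$ for $j\notin I$ on some interval $[t_0,t_1]$. Let $t$ be in this interval with $\phi(t)\ne0$, and let $g\ge t_0$ be the last zero of $\phi$ before $t$. On $[u,t]$, with $u>g$, the path $\phi_I$ solves the SP in $\R^I_+$ for $\psi_I$ minus a nondecreasing function, while $\chi_I$ solves it for $\psi_I$. By (H2) and (H1), $\phi_I(t)\le\chi_I(t)+C\|\phi(u)\|\one$. Now let $u\downarrow g$.

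Finally, if $\zeta<\infty$, then $\phi(\zeta)\le\chi(\zeta-)\in K$. Hence $\phi(\zeta)\in K$, which means that $\phi(\zeta)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{det}]
We first show that for solutions $\phi,\phi'$ from $z$ and a time $s$, some solution from $z$ is at least $\phi(s)\vee\phi'(s)$ at time $s$. We may assume that $\phi(s)$ and $\phi'(s)$ are nonzero. If one of the paths has no zero in $[0,s]$, the two coincide there. Otherwise let $g,g'$ be their last zeros before $s$. If $g\ne g'$, Lemma \ref{comp} applied at $g\vee g'$ shows that $\phi(s)$ and $\phi'(s)$ are ordered. If $g=g'$, put
\[
\chi^u(t)=\Phi_{u,t}(\phi(u)\vee\phi'(u)),\qquad g<u\le t\le s.
\]
By Lemma \ref{comp}, this flow survives beyond $s$, dominates $\phi$ and $\phi'$, and increases as $u\downarrow g$. Its limit $\chi$ satisfies $\|\chi(t)\|\le\osc(\psi;[g,t])$ by \eqref{up}, and follows the flow on $(g,s]$ by Lemma \ref{cont}. Concatenating $\phi$ on $[0,g]$, $\chi$ on $(g,s]$ and the flow after $s$ gives the required solution.

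Let $M(t)$ be the coordinatewise supremum of all solutions at time $t$. It takes values in $G\cup\{0\}$ and satisfies \eqref{up}. So it has one-sided limits, has no upward jumps, and is right continuous at its zeros. Suppose that $M(s)\neq0$. By the first step there are solutions with $\phi^n(s)\to M(s)$. Then $M(t)\ge\Phi_{s,t}(\phi^n(s))\to\Phi_{s,t}(M(s))$ for $t<\zeta_s(M(s))$. Lemma \ref{comp} gives the reverse inequality, up to and including the time of death. Thus $M$ satisfies \eqref{flow} and is the largest solution.

Every solution on $[0,t]$ can be extended by the flow, so $\Gamma$ does not anticipate. Concatenation gives \eqref{restart}. If $z\le z'$, then Lemma \ref{comp} orders $\Gamma_z(\psi)$ and $\Gamma_{z'}(\psi)$ up to $\zeta_0(z')$, where both vanish. By \eqref{restart},
\begin{equation}\label{coal}
\Gamma_z(\psi)(t)=\Gamma_{z'}(\psi)(t)\qquad\text{for }t\ge\zeta_0(z').\qedhere
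\end{equation}
\end{proof}

\section{Proof of Theorem \ref{expo}}\label{sexp}

Now let the input be $X$. We record two facts that hold for every drift. First, before its death each coordinate of the flow is a continuous semimartingale with quadratic variation $\Sigma_{ii}t$. By the occupation times formula, \emph{the flow spends zero time on $\partial S$ before it dies}.

Second, let $I$ be a minimal singular set. By the Perron--Frobenius theorem and minimality, $Q_I$ has a strictly positive left eigenvector $u$ with eigenvalue $\rho(Q_I)$. Normalize it by $u\cdot\one=1$ and extend it by zero outside $I$. Then
\begin{equation}\label{perron}
u\cdot R_j\le0\qquad\text{for all }j\in[d].
\end{equation}
Before death, $0<u\cdot\Phi_{0,t}(x)\le u\cdot x+u\cdot X(t)$. Consequently
\begin{equation}\label{death}
\|x_I\|\le\eta\quad\Longrightarrow\quad\zeta_0(x)\le\nu(\eta):=\inf\{t:u\cdot X(t)\le-\eta\},
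\end{equation}
and $\nu(\eta)\to0$ a.s.\ as $\eta\downarrow0$.

\begin{proof}[Proof of Theorem \ref{expo}]
Let $\mu=0$. The strong Markov property, Brownian scaling and Lemma \ref{comp} give
\begin{equation}\label{mult}
p(LL')\ge p(L)p(L'),\qquad q(LL')\le q(L)q(L').
\end{equation}
From any point of $G$ the flow enters the interior of $S$, and so it reaches $\{x\ge2\cdot\one\}$ with positive probability. In particular $p(2)>0$.

We next show that $q\le Cp$. Let $c_0>0$. By \eqref{death} and \eqref{up}, there is $\eta\in(0,1)$ such that the flow from any $x\notin G_\eta$ with $\|x\|=1$ reaches norm $2$ with probability at most $c_0$. Every $x\in G_\eta$ dominates one of the finitely many points of $G$ with coordinates in $\{0,\eta\}$. So from $G_\eta$ the flow reaches $\{x\ge2\cdot\one\}$ with probability at least some $c_1>0$.

Let $S_k$ be the first time that $\|\Phi\|=2^k$. Put $p_k=p(2^k)$, $q_k=q(2^k)$ and $g_k=\PP(S_k<\infty,\ \Phi_{S_k}\in2^kG_\eta)$. Then
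\begin{equation}\label{good}
q_{k+1}\le g_k+c_0q_k,\qquad p_{k+1}\ge c_1g_k,\qquad p_{k+1}\ge p(2)p_k.
\end{equation}
With $c_0=p(2)/2$ we obtain $q_{k+1}/p_{k+1}\le1/c_1+q_k/(2p_k)$. So $q_k/p_k$ is bounded, and by monotonicity $p\le q\le Cp$ on $[1,\infty)$. By \eqref{mult} and Fekete's lemma, $-\log p(L)/\log L$ converges to its infimum and $-\log q(L)/\log L$ to its supremum. The two limits agree, and calling them $\alpha$ gives the stated bounds.

If $\rho(Q)\ge1$, then by \eqref{perron} $u\cdot\Phi$ is a nonnegative supermartingale. Thus $p(L)\le1/L$ and $\alpha\ge1$.

If $\rho(Q)<1$, we use a test function in the spirit of \cite{RW}. Let $w^\top=\one^\top R^{-1}$, so that $w\ge\one$, and let $N(x)=w\cdot x+\ve|x|$. For small $\ve$ we have $R_j\cdot\nabla N>0$ on $S\setminus\{0\}$. Since $d\ge2$, $N\tr(\Sigma\nabla^2N)$ is bounded below by a positive constant, while $\nabla N$ is bounded. Hence $\tr(\Sigma\nabla^2N^\gamma)\ge0$ for some $\gamma<1$. So $N(\Phi)^\gamma$ is a submartingale until $\Phi$ dies or reaches norm $L$. This time is finite, because $w\cdot\Phi\ge w\cdot X$ before death. Optional stopping gives $q(L)\ge cL^{-\gamma}$, and so $\alpha<1$.
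\end{proof}

\section{Proof of Theorem \ref{strong} and Corollary \ref{wedge}}\label{sstrong}

The flow from $\ve\one$ cannot die before $X$ has oscillated by $\ve$, so the restarts of $Z^\ve$ do not accumulate. Applying Lemma \ref{comp} between restarts gives, for every path of $X$,
\begin{equation}\label{upper}
\Gamma_z(X)\le Z^\ve .
\end{equation}
All the processes involved agree until the stopping time $\zeta_0(z)$. By \eqref{restart} and the strong Markov property of $X$, it suffices to prove the theorem for $z=0$. Set
\[
m(\ve)=\E\int_0^{\zeta_0(\ve\one)}e^{-t}dt=1-\E e^{-\zeta_0(\ve\one)}.
\]
The lifetimes of $Z^\ve$ are i.i.d. So for bounded measurable $f$,
\begin{equation}\label{renew}
\E\int_0^\infty e^{-t}f(Z^\ve(t))\,dt=\frac{a_f(\ve)}{m(\ve)},\quad\text{where}\quad a_f(\ve)=\E\int_0^{\zeta_0(\ve\one)}e^{-t}f(\Phi_{0,t}(\ve\one))\,dt .
\end{equation}

\begin{proof}[Proof of part 2]
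Let $Z$ be an adapted solution that spends zero time at the origin. We may assume that the filtration satisfies the usual conditions. By \eqref{flow} at rational times, $Z$ spends zero time on $\partial S$. Hence
\[
w(\ve)=\E\int_0^\infty e^{-t}1_{\{Z(t)\not\ge\ve\one\}}\,dt\to0\qquad\text{as }\ve\downarrow0.
\]
Define stopping times by $\tau_0=0$ and
\[
\sigma_k=\inf\{t\ge\tau_{k-1}:Z(t)\ge\ve\one\},\qquad\tau_k=\zeta_{\sigma_k}(\ve\one),\qquad k\ge1 .
\]
Then $\tau_k\to\infty$. On $[\sigma_k,\tau_k)$ we have $Z(t)\ge\Phi_{\sigma_k,t}(\ve\one)$ by Lemma \ref{comp}. Outside these intervals $Z(t)\not\ge\ve\one$.

Take $f(x)=d^{-1}\sum_i(1-e^{-x_i})$ and put $n(\ve)=\E\sum_ke^{-\sigma_k}$. The strong Markov property of $X$ at the times $\sigma_k$ gives
\[
\E\int_0^\infty e^{-t}f(Z(t))\,dt\ge n(\ve)a_f(\ve),\qquad n(\ve)m(\ve)=\E\sum_k\int_{\sigma_k}^{\tau_k}e^{-t}dt\ge1-w(\ve).
\]
Since $a_f(\ve)\le m(\ve)$, these bounds and \eqref{renew} yield
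\[
\E\int_0^\infty e^{-t}\big(f(Z^\ve(t))-f(Z(t))\big)\,dt\le w(\ve).
\]
But $Z\le\Gamma_0(X)\le Z^\ve$, and $f$ is strictly increasing in each coordinate. Thus $Z^\ve\to Z$ in measure, and a.s.\ $Z(t)=\Gamma_0(X)(t)$ for almost every $t$. By right continuity this holds for all $t$.
\end{proof}

\begin{proof}[Proof of part 3]
First let $\mu=0$. After reaching $\{x\ge\sqrt s\,\one\}$, the flow survives for a further time $s$ with probability bounded below. So $\PP(\zeta_0(\one)>s)\ge cs^{-\alpha/2}$ for $s\ge1$. By scaling, for any value of $\alpha$,
\begin{equation}\label{mlow}
m(\ve)\ge c\,\ve^2\int_1^{\ve^{-2}}s^{-\alpha/2}ds .
\end{equation}
The mean number of lifetimes of $Z^\ve$ that begin by time $T$ is at most $e^T/m(\ve)$. Therefore, for $\ve<\delta$,
\[
\PP\big(\|Z^\ve(t)\|\ge\delta\text{ for some }t\le T\big)\le\frac{e^Tq(\delta/\ve)}{m(\ve)}\le\frac{C_{T,\delta}\,\ve^{\alpha-2}}{\int_1^{\ve^{-2}}s^{-\alpha/2}ds}.
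\]
This tends to zero if $\alpha\ge2$. By \eqref{upper}, $\Gamma_0(X)\equiv0$ a.s. Girsanov's theorem extends the conclusion to every $\mu$.
\end{proof}

\begin{proof}[Proof of part 1]
We apply Lemma \ref{limit} of the Appendix to $(X,Z^{\ve_n})$, where $\ve_n\downarrow0$. Conditions (C1) and (C2) are immediate. For (C3), apply \eqref{death} at the first time in $[s,s']$ that $\|Z^{\ve_n}_I\|<\eta$. With probability close to one for small $\eta$, the process is then restarted within time $h$, and at the restart all its coordinates equal $\ve_n$. We obtain an adapted solution $Z$, on some filtered space, as a weak limit.

To see that $Z$ spends zero time at the origin, first let $\mu=0$. By \eqref{death} and scaling, the flow from any point of norm at most $r$ dies within time $r^2$ with probability at least $c$. So from any starting point, the mean time that it spends in $\{0<\|x\|\le r\}$ is at most $Cr^2$. Splitting into dyadic shells, the mean time that the flow from $\ve\one$ spends in $\{0<\|x\|\le\delta\}$ is at most
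\[
C\ve^2+C\sum_{k\ge0:\,2^k\ve<\delta}q(2^k)4^k\ve^2\le C\ve^\alpha\delta^{2-\alpha},\qquad\ve\le\delta .
\]
By \eqref{mlow}, $m(\ve)\ge c\ve^\alpha$ for small $\ve$. So \eqref{renew} gives
\[
\E\int_0^T1_{\{\|Z^\ve(t)\|\le\delta\}}\,dt\le C_T\delta^{2-\alpha}.
\]
For general $\mu$, Girsanov's theorem and the Cauchy--Schwarz inequality give the same bound with $\delta^{1-\alpha/2}$ on the right. By Fatou's lemma, $Z$ spends zero time at the origin.

The proof of part 2 now shows that $Z=\Gamma_0(X)$, that $Z$ spends zero time on $\partial S$, and that $Z^\ve\to Z$ in measure. Each $Z^\ve$ is a measurable non-anticipating functional of $X$. By right continuity, $Z$ is adapted to the augmented filtration of $X$. These conclusions depend only on the law of $X$, so they hold on any probability space. The strong Markov property follows from \eqref{restart}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{wedge}]
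Write $\alpha_0=(\theta_1+\theta_2)/\xi$. Since $\alpha_0\ge1$, we have $\xi<\pi$, and the cone generated by the two reflection directions meets the wedge only at the vertex. Map the wedge linearly onto the quadrant and normalize the reflection matrix to have unit diagonal. The cone condition says that this matrix is $\Id-Q$ with $Q\ge0$ and $Q_{12}Q_{21}\ge1$.

The function $r^{\alpha_0}\cos(\alpha_0\theta-\theta_1)$ of \cite{VW} is harmonic and comparable to $r^{\alpha_0}$ in the wedge, and its derivatives in the reflection directions vanish on the corresponding sides. Optional stopping shows that $q(L)$ is comparable to $L^{-\alpha_0}$. Hence $\alpha=\alpha_0$.

The ESP imposes no condition across a visit to the vertex. A compact interval without such a visit splits into finitely many intervals during which the path meets at most one side, and on these the ESP is the SP. Since the cones in the ESP are closed, its condition extends to intervals that begin at the vertex. Thus the ESP and the CSP have the same solutions, and Theorem \ref{strong} gives existence, uniqueness and adaptedness.

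By \cite[Theorem 2.3]{LLR}, under the solution of the submartingale problem the coordinate process solves the ESP for a Brownian motion with drift $\mu$ in the coordinate filtration. It also spends zero time at the vertex. It is therefore the image of that Brownian motion under $\Gamma_z$, which identifies the law.
\end{proof}

\section{Proof of Theorem \ref{ht}}\label{squeue}

Let $T_J(t)$ be the time in $[0,t]$ during which the set of empty queues is exactly $J$, and let $T^n_J(t)=T_J(r_n^2t)/r_n$. Then
\begin{equation}\label{bal}
W^n=W^n(0)+X^n+\sum_{J\ne\emptyset}v_JT^n_J,\qquad (v_J)_i=\begin{cases}c_i,&i\in J,\\ c_i-c_i(J),&i\notin J.\end{cases}
\end{equation}
Note that $v_{\{j\}}=c_jR_j$. Put $B=\sum_{|J|\ge2}T_J$, with scaled version $B^n$. Thus $W^n$ solves the SP for an input that differs from $X^n$ by a process whose variation is at most $C\,dB^n$. Also, $W^n$ has no downward jumps and satisfies \eqref{up} with $\psi=X^n$.

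Two copies of the system with the same arrivals stay ordered. Indeed, if $W\le W'$ and $W_i=W_i'>0$, then $W$ has at least as many empty queues, so $W_i$ decreases at least as fast as $W'_i$. By \emph{subsystem $I$} we mean the queues in $I$, run as if all others were always busy. It has data $(Q_I,\Sigma_I,\mu_I)$. By the same argument it dominates $W_I$ when it starts above $W_I$.

\begin{prop}\label{occ}
For any $Q$, any heavy-traffic sequence, any initial states and any $t,\delta>0$, the following hold.
\begin{itemize}
\item[(a)] $\int_0^t1_{\{W^n\in G_\delta\}}\,dB^n\to0$ in probability.
\item[(b)] If $\rho(Q)<1$, then $\E B^n(t)\to0$.
\item[(c)] If $\alpha<2$, then $\lim_{\ve\downarrow0}\limsup_n\E\int_0^t1_{\{\|W^n(s)\|<\ve\}}\,ds=0$.
\end{itemize}
\end{prop}

\begin{proof}
We use induction on the number of queues. Statement (b) is trivial for at most one queue. Assume it for fewer than $d$ queues.

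\emph{Step 1: proof of (a).} The set $G_\delta$ is the union, over regular $I\ne[d]$, of the sets $H_I=\{x:x_j\ge\delta\text{ for all }j\notin I\}$. Fix $I$. Consider the successive intervals that begin when $W^n$ enters $H_I$ and end when a queue outside $I$ empties. By \eqref{up}, $X^n$ oscillates by at least $\delta$ between two such intervals. So the number of them that begin before $t$ is tight. During each one, $W^n_I$ evolves as subsystem $I$, and hence dominates that subsystem started empty at the beginning of the interval. By the induction hypothesis, the increase of $B^n$ over the part of the interval before $t$ tends to zero in mean. This proves (a). It also verifies hypothesis (ii) of Lemma \ref{cont} for $(X^n,W^n)$, with errors tending to zero in probability.

\emph{Step 2: passing from one level to the next.} Fix $\gamma>\alpha$. In this step and the next we work with the unscaled $n$th system. An \emph{attempt at level $\ell$} starts from a state $x\ge\ell\one$. It succeeds when $W\ge L\ell\one$. It fails if, before then, $W$ leaves $\ell G_\delta$, or time $t_0\ell^2$ elapses, or $B$ increases by $\ell$. We claim that $L>1$ and $\delta,t_0,\ve_0,\ell_0,n_0$ can be chosen so that
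\begin{equation}\label{att}
\PP(\text{the attempt succeeds})\ge L^{-\gamma}\qquad\text{whenever } n\ge n_0,\ \ell_0\le\ell\le\ve_0r_n .
\end{equation}

By Theorem \ref{expo}, choose $L$ with $p(2L)>L^{-\gamma}$. Choose $t_0$ and $\delta$ so that, with probability greater than $L^{-\gamma}$, the driftless flow from $\one$ reaches $\{x\ge2L\one\}$ before time $t_0$ without leaving $G_{2\delta}$. By Girsanov's theorem, there is $\ve_0>0$ such that this remains true for all drifts $\beta\mu$ with $0\le\beta\le\ve_0$.

By monotonicity it suffices to prove \eqref{att} for $x=\ell\one$. If no $\ell_0,n_0$ worked, \eqref{att} would fail along a sequence with $n\to\infty$, $\ell\to\infty$ and $\ell/r_n\to\beta\in[0,\ve_0]$. Along it, $(\Pi_n,\ell)$ is a heavy-traffic sequence with drift $\beta\mu$. Use Skorokhod's representation and pass to a subsequence along which the convergence in (a) is almost sure. By Lemma \ref{cont}, on the event described above the attempt eventually succeeds. Fatou's lemma gives a contradiction.

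\emph{Step 3: a recursion.} Let a cost accrue at a rate in $[0,1]$ that depends on the state. Let $F(\ell)$ be the supremum, over initial states, of the mean cost until $W\ge\ell\one$. Let $D(\ell)$ be the supremum of the mean cost of an attempt at level $\ell$. By repeating attempts until one succeeds, we get
\[
F(L\ell)\le L^\gamma\big(F(\ell)+D(\ell)\big)
\]
in the range \eqref{att}. Moreover $F(\ell_0)\le C$ for large $n$. This is because $\Pi_n\to\Pi$, so in each unit of time, with probability bounded below, every queue receives more work than $\ell_0$ plus the maximal speed. Put $\ell_j=L^j\ell_0$, and let $k=k_n$ be the largest integer with $\ell_k\le\ve_0r_n$. Then
\begin{equation}\label{rec}
F(\ell_k)\le CL^{\gamma k}+\sum_{j<k}L^{\gamma(k-j)}D(\ell_j).
\end{equation}

Suppose that the cost rate vanishes on $\{x\ge\ell_k\one/2\}$. Divide time into rounds. In each round, wait until $W\ge\ell_k\one$, and then run until $W\not\ge\ell_k\one/2$ or time $\ell_k^2$ has elapsed. The second phase is free. Since $\ell_k$ is comparable to $r_n$ and $X^n\Rightarrow X$, it lasts the full time $\ell_k^2$ with conditional probability bounded below. So the mean number of rounds begun before $r_n^2t$ is bounded, and
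\begin{equation}\label{total}
\text{the mean cost during }[0,r_n^2t]\text{ is at most }C_tF(\ell_k).
\end{equation}

\emph{Step 4: proof of (b) and (c).} For (b), Theorem \ref{expo} allows us to take $\gamma<1$. Let the cost be $B$. Then $D(\ell)\le\ell$. By (a), applied along subsequences with scale $\ell$, we have $D(\ell)/\ell\to0$ as $n,\ell\to\infty$ with $\ell\le\ve_0r_n$. By \eqref{rec} and dominated convergence,
\[
\frac{F(\ell_k)}{\ell_k}\le CL^{(\gamma-1)k}+\sum_{i=1}^kL^{(\gamma-1)i}\,\frac{D(\ell_{k-i})}{\ell_{k-i}}\to0 .
\]
Now \eqref{total} gives (b) and completes the induction.

For (c), take $\gamma<2$ and the cost rate $1_{\{\|x\|<\ve r_n\}}$, with $\ve<\ve_0/(2L)$. Then $D(\ell)\le t_0\ell^2$. Also $D(\ell)=0$ if $\delta\ell\ge\ve r_n$, since $\|x\|\ge\delta\ell$ on $\ell G_\delta$. So \eqref{rec} gives $F(\ell_k)\le Cr_n^\gamma(1+(\ve r_n)^{2-\gamma})$. By \eqref{total}, the upper limit in (c) is at most $C_t\ve^{2-\gamma}$.
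\end{proof}

The next lemma is the source of the collapse. A singular group of queues that is nearly empty produces an amount of idle time that is unbounded on the diffusion scale.

\begin{lem}\label{idle}
Let $I$ be a minimal singular set. Start the scaled subsystem $I$ at $\eta\one$, and let $\Theta^n=\sum_{J\ne\emptyset}T^n_J$ be the scaled time during which at least one of its queues is empty. For all $h,M>0$,
\[
\lim_{\eta\downarrow0}\limsup_n\PP(\Theta^n(h)<M)=0 .
\]
\end{lem}

\begin{proof}
We may assume that $I=[d]$, so that $G_\delta=\{x\in S:\|x\|\ge\delta\}$. Let $\sigma$ be the minimum of $h$ and the time at which $\Theta^n$ reaches $M$. Let $\mathcal L=\frac12\tr(\Sigma\nabla^2)+\mu\cdot\nabla$. Suppose that $f$ has bounded derivatives of orders one to three. The functions $|x|^2$ are uniformly integrable under the measures $\Pi_n$, so by Taylor's formula the generator of $X^n$ applied to $f$ converges uniformly to $\mathcal Lf$. By \eqref{bal}, for stopping times $\tau\le\sigma$,
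\begin{equation}\label{dynkin}
\E f(W^n(\tau))=f(\eta\one)+\E\int_0^\tau\mathcal Lf(W^n)\,ds+\sum_J\E\int_0^\tau v_J\cdot\nabla f(W^n)\,dT_J^n+o(1).
\end{equation}

First take $f_1(x)=(|x|^2+\ve^2)^{1/2}$. We have $|\nabla f_1|\le1$ and, since $d\ge2$, $\tr(\Sigma\nabla^2f_1)\ge c/f_1$. The left side of \eqref{dynkin} is bounded by \eqref{up} and Doob's inequality. Hence
\begin{equation}\label{inv}
\limsup_n\E\int_0^\sigma\frac{ds}{f_1(W^n(s))}\le C_1,
\end{equation}
where $C_1$ depends on $h$ and $M$ but not on $\ve,\eta\in(0,1)$.

Next let $u$ be as in \eqref{perron}, and put $U=u\cdot W^n$ and $\lambda=2|u\cdot\mu|/(u\cdot\Sigma u)$. Choose a smooth nondecreasing $\omega$ that equals $0$ on $[0,\ve]$ and $1$ on $[\sqrt\ve,\infty)$, with $\omega'(s)\le4/(s\log(1/\ve))$. Define
\[
g_\ve(s)=\int_0^se^{-\lambda v}\omega(v)\,dv,\qquad f_2(x)=g_\ve(u\cdot x).
\]
By the choice of $\lambda$, and because $u$ is strictly positive,
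\[
\mathcal Lf_2(x)\le\tfrac12(u\cdot\Sigma u)\,\omega'(u\cdot x)\le\frac{C}{f_1(x)\log(1/\ve)}.
\]
In \eqref{dynkin} for $f_2$, the terms with $|J|=1$ are nonpositive by \eqref{perron}. The integrals with $|J|\ge2$ are bounded by $CM$ and involve only times at which $\|W^n\|\ge\ve$. Their means tend to zero by Proposition \ref{occ}(a). Stopping when $U\ge a$ and using \eqref{inv}, we get
\[
g_\ve(a)\limsup_n\PP\big(U(s)\ge a\text{ for some }s\le\sigma\big)\le\eta+\frac{CC_1}{\log(1/\ve)} .
\]
If instead $U<a$ on $[0,\sigma]$ and $\Theta^n(h)<M$, then $\sigma=h$ and the integral in \eqref{inv} is at least $h/(Ca+\ve)$. Applying Markov's inequality and letting $\ve\downarrow0$ gives
\[
\limsup_n\PP(\Theta^n(h)<M)\le\frac{\eta}{\int_0^ae^{-\lambda v}dv}+\frac{CC_1a}{h}.
\]
Let $\eta\downarrow0$ and then $a\downarrow0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ht}]
If $\rho(Q)<1$, the result follows from \eqref{bal}, Proposition \ref{occ}(b) and (H1).

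Let $\rho(Q)\ge1$, with $Q$ irreducible. We apply Lemma \ref{limit}. Conditions (C1) and (C2) have already been checked. For (C3), let $\tau$ be the first time in $[s,s']$ that $\|W^n_I\|<\eta$, and work on the event that there is such a time. Let $\Theta_i$ be the scaled idle time of queue $i$ during $[\tau,\tau+h]$. After $\tau$, $W^n_I$ lies below subsystem $I$ started from $\eta\one$. So by Lemma \ref{idle}, for any $M$ we have $\max_i\Theta_i\ge M$ except on an event whose probability vanishes as $n\to\infty$ and then $\eta\downarrow0$.

Queue $k$ is idle while queue $i$ is busy for a scaled time at least $\Theta_k-\Theta_i$. During that time the speed of queue $i$ is at least $c_i+c_kQ_{ik}$. Therefore \eqref{bal} gives
\[
0\le W^n_i(\tau+h)\le\Lambda_n+c_i\Theta_i-c_kQ_{ik}(\Theta_k-\Theta_i),
\]
where $\Lambda_n=\|W^n(0)\|+2\osc(X^n;[0,s'+h])$ is tight. If $Q_{ik}>0$, this reads $\Theta_i\ge c\Theta_k-C\Lambda_n$. By irreducibility, $\min_i\Theta_i\ge c\max_i\Theta_i-C\Lambda_n$. Taking $M$ large, we see that with probability close to one every queue empties during $[\tau,\tau+h]$. This proves (C3).

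Thus each subsequence has a limit point $(X,Z)$ in which $Z$ is an adapted solution of the CSP. If $\alpha<2$, then $Z$ spends zero time at the origin by Proposition \ref{occ}(c), and Theorem \ref{strong}(2) gives $Z=\Gamma_z(X)$. If $\alpha\ge2$, Theorem \ref{strong}(3) gives the same conclusion.
\end{proof}

\section{Proof of Theorem \ref{stat} and Proposition \ref{ex}}\label{sstat}

\begin{proof}[Proof of Theorem \ref{stat}]
\emph{Part 1.} Queue $i$ is dominated by an $M/G/1$ queue of speed $c_i$. For large $n$ this queue is stable, with stationary mean workload $O(r_n)$ by the Pollaczek--Khinchine formula. From any bounded set, the system empties during a long enough interval without arrivals. So $W$ is regenerative with finite mean cycle length. It has a unique stationary law, whose scaled version $\pi_n$ satisfies $\pi_n(\|x\|>M)\le C/M$.

Let $f:S\to[0,1]$ be continuous and nondecreasing. Compare the stationary system with the systems started at $0$ and at $M\one$, and average over $[0,T]$. Theorem \ref{ht} gives
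\[
\frac1T\int_0^T\E f(\Gamma_0(X)(t))\,dt\le\liminf_n\pi_n(f)\le\limsup_n\pi_n(f)\le\frac1T\int_0^T\E f(\Gamma_{M\one}(X)(t))\,dt+\frac CM .
\]
By \eqref{restart} and monotonicity, the law of $\Gamma_0(X)(t)$ is stochastically increasing in $t$. By the first inequality these laws are tight, so they converge to some $\pi$. By \eqref{death}, $\zeta_0(z)<\infty$ a.s., and by \eqref{coal} the limit from every $z$ is $\pi$. Letting $T\to\infty$ and then $M\to\infty$ gives $\pi_n(f)\to\pi(f)$. Such functions determine a measure, so $\pi_n\Rightarrow\pi$. Finally, $\pi$ dominates the law of each $\Gamma_0(X)(t)$ and $\partial S$ is a decreasing set, so the last assertion follows from Theorem \ref{strong}.

\emph{Part 2.} Here $(\Pi,r_n)$ is a heavy-traffic sequence with $\mu=0$ for every $r_n\to\infty$. A stationary law would dominate the system started empty, and force its scaling limit to vanish. For $\alpha<2$ this contradicts Theorems \ref{ht} and \ref{strong}.

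Let $\alpha>2$. Then $\E\sup_t\|\Phi_t\|^2<\infty$ by Theorem \ref{expo}, and $\Phi$ dies a.s. So we can choose $t$ with $\E\|\Phi_t\|^2<1/4$ and $\PP(\zeta_0(\one)=t)=0$. If $W^n(0)=\one$, then $W^n(t)\Rightarrow\Phi_t$ by Theorems \ref{ht} and \ref{strong}(3). The variables $|X^n(t)|^2$ are uniformly integrable, since they converge in law and have constant mean. By Doob's inequality and \eqref{up}, so are the variables $\|W^n(t)\|^2$. Since $x\le\|x\|\one$, there is $\ell_0$ such that
\[
\E_x\big\|W(t\|x\|^2)\big\|^2\le\tfrac12\|x\|^2\qquad\text{whenever }\|x\|\ge\ell_0 .
\]
Iterating this state-dependent drift condition, as in \cite{MT}, shows that the mean time to enter $\{\|x\|<\ell_0\}$ from $x$ is at most $2t\|x\|^2$. From this set, run the system for time $\ell_0/\min_ic_i$. With a fixed positive probability there is no arrival and the system empties. In any case the final state has bounded second moment. So the mean time to reach $0$ from $x$ is at most $C(1+\|x\|^2)$, which is integrable with respect to $\Pi$.
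\end{proof}

\begin{proof}[Proof of Proposition \ref{ex}]
\emph{Part 1.} Let $e_m$ be the elementary symmetric polynomial of degree $m$. It is multilinear, so $\tr(\Sigma\nabla^2e_m)=0$. Counting monomials gives
\[
R_j\cdot\nabla e_m=\big(1-\kappa(d-m)\big)e_{m-1}\qquad\text{on }\{x_j=0\}.
\]
Also $\rho(Q_I)=\kappa(|I|-1)$. If $\kappa=1/(d-m)$, then $K=\{x\in S:e_m(x)=0\}$ and $e_m(\Phi)$ is a continuous nonnegative local martingale. Optional stopping gives $p(L)\le L^{-m}\le q(L)$, so $\alpha=m$.

If $\kappa<1/(d-2)$, then $K=\{0\}$. For small $\delta>0$, the function $f=e_2+\delta e_1^2$ is comparable to $|x|^2$. It satisfies $R_j\cdot\nabla f\ge0$ on $\{x_j=0\}$ and $\tr(\Sigma\nabla^2f)=2\delta\tr\Sigma>0$. Hence $f(\Phi)^\gamma$ is a local submartingale for some $\gamma<1$. This gives $q(L)\ge cL^{-2\gamma}$, so $\alpha<2$.

If $\kappa>1/(d-2)$, then $e_2(\Phi)$ is a nonnegative supermartingale. Before death its compensator is a positive multiple of $\int e_1(\Phi)\,d(\one\cdot Y)$, where $Y$ is the regulator. So this integral has finite mean. Choose $\eta$ as in Section \ref{sexp} with $c_0=1/8$. For the flow from $x\in G_\eta$ with $\|x\|=1$, consider the mean of the integral up to the exit from $G\cap\{1/2<\|\cdot\|<2\}$. It is positive, since the flow can reach a face and be pushed there before this exit. It is lower semicontinuous in $x$ by Lemma \ref{cont}, and so it is bounded below. Applying this after each $S_k$ and scaling, we get $\sum_k4^kg_k<\infty$. By \eqref{good}, $\sum_k4^kq_k<\infty$, and so $\alpha>2$.

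\emph{Part 2.} Take $I\neq[d]$ minimal subject to $\rho(Q_I)>1$, and let $u$ be its strictly positive, normalized left Perron vector. Start the flow from a point whose coordinates are at most $\eta$ in $I$ and at least $1$ outside $I$. Before death,
\[
0<u\cdot\Phi_{0,t}(x)\le\eta+u\cdot X(t)-(\rho(Q_I)-1)\sum_{j\in I}u_jY_j(t).
\]
For small $\eta$, with high probability the flow therefore dies while $X$ and $Y_I$ are still small. The coordinates outside $I$ then stay above $1/2$ until death, so the death is a jump. Since $\alpha<2$, the process $\Gamma_z(X)$ enters the interior of $S$, and so it reaches such starting points with positive probability.

Now let $d=3$, $\Sigma=\Id$ and $Q_{12}=Q_{21}=2$, with all other entries zero. The flow dies exactly when its first two coordinates vanish together. By Corollary \ref{wedge}, $\alpha\le(4/\pi)\arctan2<2$. So $p(2L)>L^{-2}$ for some $L$. Regular sets remain regular under small changes of $Q$. The Harrison--Reiman map is continuous in the matrix, because a change of matrix can be absorbed into the input in (H1). The proof of Lemma \ref{cont} then shows that $p(L)>L^{-2}$ for all nearby matrices, and for these Theorem \ref{expo} gives $\alpha<2$. Nearby matrices with positive off-diagonal entries form the required open set.
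\end{proof}

\section{Appendix}

\begin{lem}\label{limit}
Let $(X^n,W^n)$ be c\`adl\`ag processes, with $W^n$ taking values in $S$, such that $X^n\Rightarrow X$ and $W^n(0)\to z\in G\cup\{0\}$. Suppose that the increments of $X^n$ after any time are independent of the history of $(X^n,W^n)$ up to that time. Assume the following.
\begin{itemize}
\item[(C1)] There are constants $\ve_n\to0$ with $W^n_i(t)\le W^n_i(s)+\osc(X^n;[s,t])+\ve_n$ for all $i$ and $s\le t$.
\item[(C2)] Hypotheses (i) and (ii) of Lemma \ref{cont} hold for $(X^n,W^n)$, with the errors in (ii) tending to zero in probability.
\item[(C3)] For each minimal singular $I$, each $j\notin I$, and all $0\le s<s'$ and $h,a>0$,
\[
\lim_{\eta\downarrow0}\limsup_n\PP\Big(\inf_{[s,s']}\|W^n_I\|<\eta,\ \inf_{[s,s'+h]}W^n_j>a\Big)=0 .
\]
\end{itemize}
Then each subsequence has a further subsequence along which $(X^n,W^n)\Rightarrow(X,Z)$, coordinatewise in $M_1$. Here $Z$ solves the CSP from $z$ for $X$, and $Z$ is adapted to a filtration for which $X$ is a Brownian motion.
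\end{lem}

\begin{proof}
By (C1), $X^n$ and the values of $W^n$ at rational times are jointly tight, and they determine $W^n$. Passing to a subsequence and using Skorokhod's representation, we may assume that a.s.\ $X^n\to X$ locally uniformly and $W^n(t)\to w(t)$ for all rational $t$. We may also assume that the errors in (C2) tend to zero a.s.

The function $w$ satisfies \eqref{up} on the rationals. So $Z(t)=w(t+)$ is c\`adl\`ag and has no upward jumps. Comparing with rational times on either side of $t>0$, (C1) gives
\begin{equation}\label{sand}
Z(t)\le\liminf_nW^n(t_n)\le\limsup_nW^n(t_n)\le Z(t-)\qquad\text{whenever }t_n\to t .
\end{equation}
We have $Z(0)=z$, by (C1) if $z=0$ and by Lemma \ref{cont} if $z\in G$.

We check that $Z$ never visits $K\setminus\{0\}$. If it does so at time $t$, then $t>0$, and $Z_I(t)=0<Z_j(t)$ for some minimal singular $I$ and some $j\notin I$. As $Z_j(t-)\ge Z_j(t)$, there are rationals $s<t<s'$ and $h,a>0$ such that $Z_j>2a$ on a neighborhood of $[s,s'+h]$. By \eqref{sand}, for each $\eta$ the event in (C3) then occurs for all large $n$. By Fatou's lemma, each of these countably many possibilities has probability zero.

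If $Z(s)\in G$, choose rationals $s_n\downarrow s$ so slowly that $W^n(s_n)\to Z(s)$. By Lemma \ref{cont}, $Z$ follows the flow from $Z(s)$ until its death time $\zeta$. If $\zeta<\infty$, then $Z(\zeta)\le Z(\zeta-)\in K$, and so $Z(\zeta)=0$. Thus \eqref{flow} holds and $Z$ solves the CSP.

The increments of $X$ after a rational time are independent of the values of $(X,w)$ up to that time, since independence passes to weak limits. So $X$ is a Brownian motion for the right-continuous filtration generated by $(X,w)$, and $Z$ is adapted to it.

Finally, $W^n\to Z$ at $0$ and at all continuity points of $Z$. For $t_1<t_2<t_3$, (C1) bounds the distance from $W_i^n(t_2)$ to the segment joining $W_i^n(t_1)$ and $W^n_i(t_3)$ by $\osc(X^n;[t_1,t_3])+\ve_n$. So the $M_1$ oscillation modulus is asymptotically negligible. Together with convergence on a dense set containing $0$, this implies $M_1$ convergence \cite[Theorem 12.5.1]{Whitt}.
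\end{proof}

\end{document}
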